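\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fg}{mod}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fs}{\mathfrak s}

\begin{document}

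\title{Grade conditions and intersection multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a commutative Noetherian local ring, and let $M$ and $N$ be finitely generated $R$-modules, both of finite projective dimension, whose tensor product has finite length. We show that Serre's dimension inequality, vanishing and positivity all fail for such pairs. The dimension inequality fails over Gorenstein isolated singularities of every dimension at least five, which answers a question of Ma. The multiplicity of a proper intersection can be zero or negative over a four-dimensional hypersurface with an isolated singularity. Vanishing fails over a five-dimensional Cohen--Macaulay domain and over a Gorenstein ring. The first two results rest on an approximation theorem, proved by taking mapping cones under a grade condition.
\end{abstract}

\maketitle

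\section{\bf Introduction}

Let $R$ be a regular local ring, and let $M$ and $N$ be non-zero finitely generated $R$-modules such that $M\otimes_RN$ has finite length. Serre \cite{S} defined their intersection multiplicity by
$$\chi(M,N):=\sum_{i\geqslant 0}(-1)^i\ell(\Tor_i^R(M,N))$$
and considered the following statements.
\begin{enumerate}
\item[(D)] $\dim M+\dim N\leqslant\dim R$.
\item[(V)] If $\dim M+\dim N<\dim R$, then $\chi(M,N)=0$.
\item[(P)] If $\dim M+\dim N=\dim R$, then $\chi(M,N)>0$.
\end{enumerate}
He proved (D), and he proved (V) and (P) in the unramified case. In general, (V) is due to Roberts \cite{R1} and to Gillet and Soul\'e \cite{GS}, and the inequality $\chi(M,N)\geqslant0$ is due to Gabber (see \cite{Be}). A proof of (P) is given in the recent preprint \cite{O}.

The number $\chi(M,N)$ makes sense over any local ring as soon as one of the modules has finite projective dimension. Peskine and Szpiro proposed that Serre's statements should persist in this setting, and they proved them for graded modules (\cite{PS1,PS2}). If only \emph{one} module is assumed to have finite projective dimension, then the answer is negative. Dutta, Hochster and McLaughlin \cite{DHM} found a negative multiplicity, and Ma \cite{Ma} recently disproved (D); see also \cite{K}.

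There remains the case closest to Serre's, in which \emph{both} modules have finite projective dimension; we refer to \cite{R3} for background. Here (V) holds over complete intersections and over isolated singularities (\cite{R1,GS}), and (D) holds over equicharacteristic hypersurfaces (\cite{Ho}). Roberts \cite{R2} obtained negative intersection numbers for perfect complexes in place of modules. Whether (D) always holds for two modules of finite projective dimension is posed as an open problem in \cite[Question 3]{Ma}, and as far as we know (V), (P) and non-negativity have also remained open for such pairs. We give a negative answer to each of these problems.

Our method has a parallel in work of Tang and Huang \cite{TH} on a semidualizing bimodule $\omega$. They showed that lower bounds on the cogrades of the modules $\Ext^i_R(\omega,M)$ allow one to remove these modules by successive mapping cones, the error at each step having finite relative dimension (\cite[Lemma 5.1 and Proposition 5.4]{TH}; see \cite{AB,HI} for earlier forms of the idea). We apply a similar principle, with grade in place of cograde, to a perfect complex and its dual, and we arrange that all errors have finite length. The contents of the sections are as follows.

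Section 2 fixes the notation and recalls the results that we quote.

Let $R$ be a Cohen--Macaulay local ring of positive dimension with residue field $k$, and let $L$ be a finitely generated $R$-module. In Section 3, we prove that there is an exact sequence $0\to T\to M\to L\to0$ with $\ell(T)<\infty$ and $\pd_RM<\infty$ if and only if $L$ agrees with a perfect complex on the punctured spectrum. For an isolated singularity, a theorem of Thomason and Trobaugh \cite{TT} turns this into the condition $[L]\in\mathbb Z[R]+\mathbb Z[k]$ in the Grothendieck group (Theorem \ref{thm-approx}). The use of $K$-theoretic localization to produce modules of finite projective dimension is due to Levine \cite{L} and to Roberts and Srinivas \cite{RS}, and Koszul complexes are used to shorten perfect complexes in \cite{RS,FH}. In our situation the homology need not have finite length and must be left unchanged away from the closed point. This creates obstructions in local cohomology, and it is the grade condition that removes them.

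In Section 4, we show that $\dim M+\dim N\leqslant\max\{d,2d-4\}$ whenever $\dim R=d$ and both modules have finite projective dimension (Proposition \ref{prop-bound}). We then show that the value $2d-4$ is attained over a Gorenstein isolated singularity for every $d\geqslant4$ and every ground field (Theorem \ref{thm-dim}). Thus (D) holds for all such pairs over all local rings of dimension $d$ exactly when $d\leqslant4$ (Corollary \ref{cor-dim}).

In Section 5, we write down four-dimensional isolated hypersurface singularities depending on an integer $n$. Over them we construct two-dimensional modules $M$ and $N$ of finite projective dimension with $\chi(M,N)=12n(9-n)$ (Theorem \ref{thm-pos}). Hence positivity and non-negativity fail already over hypersurfaces, where (D) and (V) are true (Corollary \ref{cor-pos}).

In Section 6, we disprove (V) for two modules of finite projective dimension, over a Cohen--Macaulay domain of dimension five and over a Gorenstein ring of dimension eight (Theorem \ref{thm-van}). These rings cannot be isolated singularities, and the construction uses syzygies and the module of \cite{DHM} instead of Theorem \ref{thm-approx}.

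\section{\bf Preliminaries}

All rings are commutative and Noetherian. Let $(R,\fm,k)$ be a local ring. We write $\fg R$ for the category of finitely generated $R$-modules, $\ell$ for length, and $(-)^*$ for $\Hom_R(-,R)$. We put $U:=\Spec R\setminus\{\fm\}$ and call $R$ an \emph{isolated singularity} if $U$ is regular. The complex of sheaves on $U$ defined by a complex of $R$-modules $X$ is denoted by $X|_U$.

Complexes are indexed homologically, with $X[1]_i=X_{i-1}$ and $H^j(X)=H_{-j}(X)$. We write $D^b(R)$ for the derived category of complexes whose total homology is finitely generated. A \emph{perfect complex} is a bounded complex of finitely generated free modules, or an object of $D^b(R)$ isomorphic to one. It can always be represented by a \emph{minimal} such complex, that is, one whose differentials have entries in $\fm$.

\begin{definition}
The \emph{grade} of $M\in\fg R$ is
$$\grade M:=\inf\{i\geqslant 0\mid\Ext^i_R(M,R)\neq0\}=\inf\{\depth R_\fp\mid\fp\in\Supp M\}.$$
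\end{definition}

If $M\neq0$, then $\grade M+\dim M\leqslant\dim R$, and equality holds when $R$ is Cohen--Macaulay; see \cite[Sections 1.2 and 2.1]{BH}.

\begin{definition}
A pair $(M,N)$ of non-zero modules in $\fg R$ is \emph{admissible} if $\pd_RM<\infty$, $\pd_RN<\infty$ and $\Supp M\cap\Supp N=\{\fm\}$.
\end{definition}

The last condition says that $M\otimes_RN$ has finite length. For a closed subset $Y$ of $\Spec R$, let $G_0(Y)$ be the Grothendieck group of finitely generated modules with support in $Y$, and put $G_0(R):=G_0(\Spec R)$. If $\pd_RN<\infty$ and $Y\cap\Supp N=\{\fm\}$, then the long exact sequence of $\Tor$ shows that $\chi(-,N)=\chi(N,-)$ is a homomorphism $G_0(Y)\to\mathbb Z$.

\begin{lemma}\label{lem-acyclic}
Let $F=(0\to F_n\to\cdots\to F_0\to0)$ be a complex of finitely generated free $R$-modules. If $\grade H_i(F)\geqslant n$ for all $i>0$, then $H_i(F)=0$ for all $i>0$.
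\end{lemma}

\begin{proof}
Otherwise, choose $\fp$ minimal in the support of $\bigoplus_{i>0}H_i(F)$. Then $\depth R_\fp\geqslant n$, and the homology of $F_\fp$ in positive degrees is non-zero of finite length. This contradicts the acyclicity lemma \cite[Chapitre I, (1.8)]{PS1}.
\end{proof}

\begin{lemma}\label{lem-planes}
Let $\fp_1,\dots,\fp_r$ be pairwise incomparable primes such that each $R/\fp_i$ is regular, and let $Y=\bigcup_iV(\fp_i)$. If $L\in\fg R$ has support in $Y$, then
$$[L]=\sum_i\ell_{R_{\fp_i}}(L_{\fp_i})\,[R/\fp_i]\quad\text{in }G_0(Y).$$
\end{lemma}

\begin{proof}
Both sides are additive in $L$, so we may assume that $L=R/\fp$ with $\fp\in Y$. If $\fp$ is one of the $\fp_i$, the equality is clear. Otherwise $\fp\supsetneq\fp_i$ for some $i$, and the right side is zero. So is the left side, because $R/\fp$ has rank zero over $R/\fp_i$ and has a finite free resolution over this ring.
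\end{proof}

We need one result from $K$-theory. Let $X$ be a Noetherian scheme and $V$ an open subscheme. By \cite[Key Proposition 5.2.2]{TT}, a perfect complex on $V$ is isomorphic in the derived category $D(V)$ to the restriction of a perfect complex on $X$ if and only if its class lies in the image of $K_0(X)\to K_0(V)$. We use it in the following form.

\begin{lemma}\label{lem-TT}
Let $R$ be an isolated singularity, and let $L\in\fg R$ satisfy $[L]\in\mathbb Z[R]+\mathbb Z[k]$ in $G_0(R)$. Then $L|_U\cong F|_U$ in $D(U)$ for some perfect complex $F$ over $R$.
\end{lemma}

\begin{proof}
As $U$ is regular, every coherent sheaf on $U$ is perfect, and restriction defines a homomorphism $G_0(R)\to K_0(U)$. It sends $[k]$ to $0$ and $[R]$ to $[\mathcal O_U]$. So $[L|_U]$ is in the image of $K_0(\Spec R)$, and the quoted result applies.
\end{proof}

\section{\bf Grade conditions and approximations}

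In this section $R$ is a Cohen--Macaulay local ring of dimension $d\geqslant1$. Our aim is to replace a perfect complex by a module of finite projective dimension without changing it on $U$.

Fix a system of parameters $a_1,\dots,a_d$. For $e\geqslant1$, put $\fq_e:=(a_1^e,\dots,a_d^e)$, and let $K_e$ be the Koszul complex on these generators. It is a free resolution of $R/\fq_e$, and $K_e^*\cong K_e[-d]$. The ideals $\fq_e$ are cofinal with the powers of $\fm$.

\vspace{0.2cm}
\noindent{\bf 3.1. Mapping cones}
\vspace{0.2cm}

The following lemma supplies the maps whose cones we shall take.

\begin{lemma}\label{lem-lift}
Let $X\in D^b(R)$ and $s\in\mathbb Z$. Assume that $H_i(X)=0$ for $i<s$ and that
$$\grade H_{s+i}(X)\geqslant d-i\quad\text{for all }i\geqslant0.$$
Then there exist $e,r\geqslant1$ and a morphism $\alpha:K_e^{\oplus r}[s]\to X$ such that $H_s(\alpha)$ is surjective.
\end{lemma}

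\begin{proof}
After a shift we may assume $s=0$. Since $R$ is Cohen--Macaulay, the grade condition says that $\dim H_i(X)\leqslant i$ for all $i\geqslant0$. In particular, $H:=H_0(X)$ has finite length. Truncation gives an exact triangle
$$X'\to X\to H\stackrel{\delta}{\longrightarrow}X'[1],$$
in which $X'[1]$ is obtained by finitely many extensions from the objects $H_i(X)[i+1]$ with $i\geqslant1$. By Grothendieck's vanishing theorem for local cohomology,
$$\varinjlim_e\Hom_{D^b(R)}(R/\fq_e,H_i(X)[i+1])\cong H^{i+1}_\fm(H_i(X))=0.$$
Direct limits are exact, so $\varinjlim_e\Hom_{D^b(R)}(R/\fq_e,X'[1])=0$.

Choose a surjection $(R/\fq_{e_0})^{\oplus r}\to H$. For $e\geqslant e_0$, let $\pi_e:(R/\fq_e)^{\oplus r}\to H$ be the induced surjection. We have just shown that $\delta\pi_e=0$ for large $e$. For such an $e$, the map $\pi_e$ lifts to the required morphism $K_e^{\oplus r}\cong(R/\fq_e)^{\oplus r}\to X$.
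\end{proof}

\begin{definition}
A \emph{model} of $L\in\fg R$ is a morphism $\varphi:F\to L$ in $D^b(R)$ such that $F$ is perfect and $\varphi_\fp$ is an isomorphism for all $\fp\in U$. It is \emph{surjective} if $H_i(F)=0$ for $i<0$ and $H_0(\varphi)$ is surjective.
\end{definition}

\begin{lemma}\label{lem-model}
Let $L\in\fg R$. If $F|_U\cong L|_U$ in $D(U)$ for some perfect complex $F$, then $L$ has a surjective model.
\end{lemma}

\begin{proof}
Represent $F$ by a bounded complex of finitely generated free modules, and let $L\to I$ be an injective resolution. The terms of $I|_U$ are flasque, and $\Gamma(U,I|_U)\cong\varinjlim_e\Hom_R(\fq_e,I)$ by Deligne's formula; see \cite[Proposition III.3.4 and Exercise III.3.7]{Ha}. Therefore
$$\Hom_{D(U)}(F|_U,L|_U)\cong H_0\Hom_R(F,\Gamma(U,I|_U))\cong\varinjlim_eH_0\Hom_R(\fq_e\otimes_RF,I).$$
So the given isomorphism is the restriction of a morphism $\fq_e\otimes_RF\to L$ in $D^b(R)$ for some $e$. Since $\pd_R\fq_e<\infty$, this morphism is a model.

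Now take any model $\varphi:F\to L$ and complete it to an exact triangle
$$C\stackrel{\beta}{\longrightarrow}F\stackrel{\varphi}{\longrightarrow}L\to C[1].$$
The homology of $C$ has finite length, and $\varphi$ is a surjective model if and only if $H_i(C)=0$ for all $i<0$. Suppose that this fails, and let $s<0$ be the least integer with $H_s(C)\neq0$. Lemma \ref{lem-lift} gives a morphism $\alpha:K_e^{\oplus r}[s]\to C$ which is surjective on $H_s$. Let $C'$ and $F'$ be the cones of $\alpha$ and $\beta\alpha$. The octahedral axiom yields an exact triangle
$$C'\to F'\to L\to C'[1].$$
Here $F'$ is perfect, $C'$ has homology of finite length, and $H_i(C')=0$ for $i\leqslant s$. After at most $-s$ such steps we reach a surjective model.
\end{proof}

Next we shorten a model from the other end. The homology modules of the dual complex need not have finite length, and now the full grade condition in Lemma \ref{lem-lift} is used.

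\begin{lemma}\label{lem-short}
If $L\in\fg R$ has a surjective model, then it has a surjective model $F\to L$ in which $F$ is a complex of finitely generated free modules concentrated in degrees $0,\dots,d$.
\end{lemma}

\begin{proof}
Let $F\to L$ be a surjective model with $F$ minimal. By Nakayama's lemma, $F_i=0$ for $i<0$. Suppose that $F$ is concentrated in degrees $0,\dots,b$ with $b>d$. It suffices to find a surjective model concentrated in degrees $0,\dots,b-1$.

For $\fp\in U$, the complex $F_\fp$ is a finite free resolution of $L_\fp$. By the Auslander--Buchsbaum formula, $H^j(F^*)_\fp\cong\Ext^j_{R_\fp}(L_\fp,R_\fp)$ is zero for $j>\depth R_\fp$. As $\depth R=d$, we obtain
$$\grade H^j(F^*)\geqslant\min\{j,d\}\quad\text{for all }j.\eqno{(3.1)}$$
In particular, $\grade H_{-b+i}(F^*)\geqslant d-i$ for all $i\geqslant0$. By Lemma \ref{lem-lift}, there is a morphism $\alpha:K_e^{\oplus r}[-b]\to F^*$ which is surjective on $H_{-b}$. We represent it by a chain map and let $G$ be its mapping cone.

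The terms of $G$ coming from $F^*$ lie in degrees $-b,\dots,0$. Those coming from the Koszul complex lie in degrees $-b+1,\dots,-b+d+1$, and $-b+d+1\leqslant0$. Moreover $H_{-b}(G)=0$, so $G_{-b+1}\to G_{-b}$ is a split surjection. Hence $G$ is homotopy equivalent to a complex $G'$ of finitely generated free modules concentrated in degrees $-b+1,\dots,0$.

Put $F':=(G')^*$. It is concentrated in degrees $0,\dots,b-1$, and dualizing the triangle of $\alpha$ gives an exact triangle
$$F'\to F\to(R/\fq_e)^{\oplus r}[b-d]\to F'[1].$$
Thus $F'\to F$ is an isomorphism on $U$. Since $b-d\geqslant1$, it is surjective on $H_0$. So the composite $F'\to F\to L$ is a surjective model.
\end{proof}

\vspace{0.2cm}
\noindent{\bf 3.2. Approximations with kernel of finite length}
\vspace{0.2cm}

The preceding lemmas combine to give our approximation theorem.

\begin{theorem}\label{thm-approx}
For $L\in\fg R$, conditions $(1)$ and $(2)$ below are equivalent. When $R$ is an isolated singularity, they are also equivalent to $(3)$.
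\begin{enumerate}
\item There is an exact sequence $0\to T\to M\to L\to0$ in $\fg R$ with $\ell(T)<\infty$ and $\pd_RM<\infty$.
\item $L|_U\cong F|_U$ in $D(U)$ for some perfect complex $F$ over $R$.
\item $[L]\in\mathbb Z[R]+\mathbb Z[k]$ in $G_0(R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$ Take for $F$ a finite free resolution of $M$.

$(2)\Rightarrow(1)$ By Lemmas \ref{lem-model} and \ref{lem-short}, there is a surjective model $F\to L$ with $F$ concentrated in degrees $0,\dots,d$. For $i>0$, the module $H_i(F)$ has finite length, and hence grade at least $d$. By Lemma \ref{lem-acyclic}, $F$ is a free resolution of $M:=H_0(F)$. The induced map $M\to L$ is surjective and is an isomorphism on $U$, so its kernel has finite length.

$(1)\Rightarrow(3)$ We have $[L]=[M]-\ell(T)[k]$ and $[M]\in\mathbb Z[R]$.

For an isolated singularity, $(3)\Rightarrow(2)$ is Lemma \ref{lem-TT}.
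\end{proof}

\begin{corollary}\label{cor-approx}
Let $R$ be an isolated singularity, and let $0\neq L\in\fg R$ satisfy $[L]=0$ in $G_0(R)$. Then there exists $M\in\fg R$ such that $\pd_RM<\infty$, $\Supp M=\Supp L$, and $M_\fp\cong L_\fp$ for all $\fp\neq\fm$.
\end{corollary}

\section{\bf The dimension inequality}

In this section we determine the largest possible value of $\dim M+\dim N$ for an admissible pair over a local ring of given dimension. The upper bound rests on the known behavior of modules of grade at most one (compare \cite{F}).

\begin{proposition}\label{prop-bound}
Let $(M,N)$ be an admissible pair over a local ring $R$ of dimension $d$. Then
$$\dim M+\dim N\leqslant\max\{d,2d-4\}.$$
\end{proposition}

\begin{proof}
If both modules have grade at least two, then both have dimension at most $d-2$. So by symmetry we may assume $\grade M\leqslant1$.

The annihilator of a module with a finite free resolution is zero or contains a non-zero-divisor (\cite[Theorem 19.8]{Mat}). Hence, if $\grade M=0$, then $\Supp M=\Spec R$ and $\dim N=0$.

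Let $\grade M=1$. By MacRae's theorem (\cite{Mac}; see also \cite[Theorem 3.1]{BE}), the zeroth Fitting ideal of $M$ has the form $gJ$ with $g\in R$ and $\grade R/J\geqslant2$. Since $V(gJ)=\Supp M$, the element $g$ is not a unit and $V(g)\subseteq\Supp M$. So $N/gN$ has finite length and $\dim N\leqslant1$. As $\dim M\leqslant d-1$, the assertion follows.
\end{proof}

Let $k$ be a field and $d\geqslant4$. For $j\geqslant0$, let $A_j$ be the subspace of the polynomial ring $k[s_0,s_1,y_1,\dots,y_{d-1}]$ spanned by the monomials of degree $2j$ in $s_0,s_1$ and of degree $(d-1)j$ in $y_1,\dots,y_{d-1}$. Put $A:=\bigoplus_{j\geqslant0}A_j$, and let $R_d$ be the localization of $A$ at $A_+:=\bigoplus_{j>0}A_j$.

\begin{lemma}\label{lem-segre}
The ring $R_d$ is a Gorenstein isolated singularity of dimension $d$.
\end{lemma}

\begin{proof}
The algebra $A$ is generated by $A_1$, and it is the homogeneous coordinate ring of $\mathbb P^1\times\mathbb P^{d-2}$ embedded by $\mathcal O(2,d-1)$. So it has dimension $d$ and is regular away from $A_+$.

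The exponents of the monomials in $A$ form the intersection of $\mathbb N^{d+1}$ with a subgroup of $\mathbb Z^{d+1}$, so $A$ is a normal affine semigroup ring. By the theorems of Hochster and of Danilov and Stanley (\cite[Theorem 6.3.5]{BH}), $A$ is Cohen--Macaulay, and its canonical module is spanned by the monomials in the relative interior of the cone of exponents. Since $s_0s_1y_1\cdots y_{d-1}\in A$, these are the monomials of $A$ in which every variable occurs. They span the principal ideal of $A$ generated by $s_0s_1y_1\cdots y_{d-1}$. Thus $A$ is Gorenstein.
\end{proof}

\begin{theorem}\label{thm-dim}
For every field $k$ and every $d\geqslant4$, there is an admissible pair $(M_0,M_1)$ over $R_d$ with $\dim M_0=\dim M_1=d-2$.
\end{theorem}

\begin{proof}
Write $R=R_d$. For $i=0,1$, let $\fp_i$ be the ideal of $R$ generated by the monomials of $A$ that are divisible by $s_i$ in the polynomial ring. Then $R/\fp_i$ is isomorphic to the local ring at the vertex of the $(d-1)$-st Veronese subring of $k[y_1,\dots,y_{d-1}]$. So it is a domain of dimension $d-1$. Every monomial in $A_+$ is divisible by $s_0$ or $s_1$, whence $\fp_0+\fp_1=\fm$.

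Choose $g_i\in\fm\setminus\fp_i$ and put $L_i:=R/(\fp_i+g_iR)$. The exact sequence
$$0\to R/\fp_i\stackrel{g_i}{\longrightarrow}R/\fp_i\to L_i\to0$$
shows that $\dim L_i=d-2$ and that $[L_i]=0$ in $G_0(R)$. By Lemma \ref{lem-segre} and Corollary \ref{cor-approx}, there is a module $M_i$ of finite projective dimension with $\Supp M_i=\Supp L_i\subseteq V(\fp_i)$. The pair $(M_0,M_1)$ has the stated properties.
\end{proof}

Proposition \ref{prop-bound} and Theorem \ref{thm-dim} answer \cite[Question 3]{Ma} in each dimension.

\begin{corollary}\label{cor-dim}
For $d\geqslant0$, the following are equivalent.
\begin{enumerate}
\item Every admissible pair over every local ring of dimension $d$ satisfies {\rm(D)}.
\item Every admissible pair over every Gorenstein isolated singularity of dimension $d$ satisfies {\rm(D)}.
\item $d\leqslant4$.
\end{enumerate}
\end{corollary}

\section{\bf Positivity over hypersurfaces}

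In this section we construct admissible pairs of complementary dimensions with $\chi\leqslant0$. We find an effective cycle that is a difference of two cycles lifting to the ambient regular ring. Its intersection numbers can be computed from the two terms, and Corollary \ref{cor-approx} realizes it by a module of finite projective dimension.

\vspace{0.2cm}
\noindent{\bf 5.1. The hypersurface}
\vspace{0.2cm}

Let $k$ be a field containing an element $\mu\neq0$ with $\mu^4\neq1$. Put $\kappa:=\mu+\mu^{-1}$, so that $\kappa\neq0$ and $\kappa^2\neq4$. Let $n\geqslant4$ be an integer such that $n-3\neq0$ in $k$. Let $Q$ be the localization of $k[x_1,x_2,x_3,w,t]$ at the origin, and set
$$\Phi:=\begin{pmatrix}w&x_3-t&\mu^{-1}x_2\\ x_3+\mu^2t&w&x_1\\ \mu x_2&x_1&w+t\end{pmatrix},\qquad f:=\det\Phi+t^n,\qquad R:=Q/(f).$$
Expanding the determinant gives
$$f=(w+t)\bigl(w^2-(x_3-t)(x_3+\mu^2t)\bigr)-w(x_1^2+x_2^2)+\kappa x_1x_2x_3+t^n.\eqno{(5.1)}$$
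The subscripts of the $x_i$ are read modulo $3$.

\begin{lemma}\label{lem-isolated}
The ring $R$ is an isolated singularity of dimension four.
\end{lemma}

\begin{proof}
Consider a point, over an algebraic closure of $k$, at which $f$ and all its partial derivatives vanish. By the Jacobian criterion, it suffices to show that this point is the origin.

The Euler derivation sends $f$ to $3f+(n-3)t^n$, so $t=0$. By (5.1), the remaining coordinates satisfy
\begin{align}
2wx_i&=\kappa x_{i+1}x_{i+2}\quad(i=1,2,3),\tag{5.2}\\
3w^2&=x_1^2+x_2^2+x_3^2,\tag{5.3}\\
w^2-x_3^2&=(\mu^2-1)wx_3,\tag{5.4}\\
w^3+\kappa x_1x_2x_3&=w(x_1^2+x_2^2+x_3^2).\tag{5.5}
\end{align}

Suppose $2w\neq0$. Multiplying (5.2) by $x_i$ gives $2wx_i^2=\kappa x_1x_2x_3$, so $x_1^2=x_2^2=x_3^2$. Then (5.5) gives $x_i^2=w^2$. Squaring (5.2), we get $\kappa^2=4$, a contradiction.

Hence $2w=0$. By (5.2), at most one $x_i$ is non-zero, and (5.3) becomes $w^2=x_1^2+x_2^2+x_3^2$. If $x_3\neq0$, then $w^2=x_3^2\neq0$, which contradicts (5.4). So $x_3=0$. Now (5.4) gives $w=0$, and then $x_1=x_2=0$.
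\end{proof}

For $i=1,2,3$, let $I_i\subseteq Q$ be generated by the $2\times2$ minors of the matrix obtained from $\Phi$ by deleting the $i$-th column. Then $\det\Phi\in I_i$, and
$$I_i+(t)=(t,\ w^2-x_i^2,\ wx_{i+1}-\mu x_ix_{i+2},\ x_ix_{i+1}-\mu wx_{i+2}).\eqno{(5.6)}$$
For $\varepsilon=\pm1$, put
$$\fs_i:=(t,w,x_i),\qquad\fe_i^{\varepsilon}:=(t,\ x_i-\varepsilon w,\ x_{i+1}-\varepsilon\mu x_{i+2}).$$
These primes of $Q$ contain $I_i+(t)$, and hence $f$. We regard them also as primes of $R$; their quotient rings are regular of dimension two. Define
$$S_i:=R/\fs_i,\qquad E_i:=R/\fe_i^{+1}\oplus R/\fe_i^{-1},\qquad Y_i:=\Supp(S_i\oplus E_i),$$
$$P_i:=R/I_iR,\qquad P:=R/(w,x_3),\qquad P':=R/(t,w).$$
In characteristic two, the two summands of $E_i$ coincide.

\begin{lemma}\label{lem-classes}
\begin{enumerate}
\item[]
\item The Hilbert--Burch complex of $I_i$ induces a free resolution
$$0\to R^2\to R^3\to R\to P_i\to0.$$
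Moreover, $\Supp P_i=Y_i$ and $[P_i]=n([S_i]+[E_i])$ in $G_0(Y_i)$.
\item The sequences $w,x_3$ and $t,w$ are $R$-regular. Moreover, $[P]=3[S_3]$ in $G_0(Y_3)$ and $[P']=[S_1]+[S_2]+[S_3]$ in $G_0(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $W:=Q/I_i$. We first compute the class of the $R$-module $W/tW$.

A prime containing $w$ and the ideal (5.6) contains $\fs_i$. In $Q_{\fs_i}$, the last two generators in (5.6) generate the ideal $(w,x_i)$, because $x_{i+1}^2-\mu^2x_{i+2}^2$ is a unit there. Hence $W/tW$ has length one at $\fs_i$.

After inverting $w$ and putting $\rho:=x_i/w$, the ideal (5.6) becomes
$$(t,\ \rho^2-1,\ x_{i+1}-\mu\rho x_{i+2}).$$
Its minimal primes are the $\fe_i^\varepsilon$. The elements $t$, $\rho-\varepsilon$ and $x_{i+1}-\mu\rho x_{i+2}$ form a regular system of parameters of $Q_{\fe_i^\varepsilon}$. So the length of $W/tW$ at $\fe_i^\varepsilon$ is two in characteristic two, and one otherwise. In either case $\Supp W/tW=Y_i$, and Lemma \ref{lem-planes} gives
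$$[W/tW]=[S_i]+[E_i]\quad\text{in }G_0(Y_i).$$

It follows that $\dim W\leqslant3$, so $I_i$ has height at least two. By the Hilbert--Burch theorem (\cite[Theorem 1.4.17]{BH}), $W$ has the free resolution $0\to Q^2\to Q^3\to Q$ given by the $3\times2$ matrix and its signed minors. Thus $W$ is Cohen--Macaulay of dimension three. As $\dim W/tW=2$, the element $t$ is $W$-regular.

Since $f$ acts on $W$ as $t^n$, it is $W$-regular too. Therefore the resolution of $W$ induces an $R$-free resolution of $P_i=W/fW=W/t^nW$. The filtration by powers of $t$ gives $[P_i]=n[W/tW]$.

(2) By (5.1), we have $f\equiv t^3(\mu^2+t^{n-3})$ modulo $(w,x_3)$, and $f\equiv\kappa x_1x_2x_3$ modulo $(t,w)$. Hence
$$P=Q/(w,x_3,t^3)\quad\text{and}\quad P'=Q/(t,w,x_1x_2x_3).$$
Both have dimension two, so the two sequences are regular on the Cohen--Macaulay ring $R$. The formulas follow from Lemma \ref{lem-planes}.
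\end{proof}

\vspace{0.2cm}
\noindent{\bf 5.2. The multiplicity}
\vspace{0.2cm}

Put $Y:=Y_3$ and $Z:=\Supp(E_1\oplus E_2)$.

\begin{lemma}\label{lem-numbers}
We have $Y\cap Z=\{\fm\}$. If $\fe=\fe_i^\varepsilon$ with $i\in\{1,2\}$ and $\varepsilon=\pm1$, then
$$\chi(P,R/\fe)=1\quad\text{and}\quad\chi(P_3,R/\fe)=3.$$
\end{lemma}

\begin{proof}
Let $j\in\{1,2,3\}$ and $\varepsilon,\delta=\pm1$. Modulo $\fe_j^\varepsilon+\fe_{j+1}^\delta$ we have
$$\delta w=x_{j+1}=\varepsilon\mu x_{j+2}=\varepsilon\delta\mu^2x_j=\delta\mu^2w.$$
As $\mu^2\neq1$, this ideal contains $w$, and then it contains all the variables. Directly from the definitions, $\fs_3+\fe_1^\varepsilon=\fs_3+\fe_2^\varepsilon=\fm$. This proves that $Y\cap Z=\{\fm\}$.

The last equalities also show that $w,x_3$ is a regular system of parameters of $R/\fe$. Since $P$ is resolved by the Koszul complex on $w,x_3$, we get $\chi(P,R/\fe)=1$.

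The ring $R/\fe$ is the localization at the origin of a polynomial ring $\Gamma$ in two variables. By Lemma \ref{lem-classes}(1), the modules $\Tor^R_j(P_3,R/\fe)$ are the localized homology modules of a graded complex
$$0\to\Gamma(-3)^2\to\Gamma(-2)^3\to\Gamma\to0.$$
This homology has finite length, and the alternating sum of its Hilbert series is
$$\frac{1-3T^2+2T^3}{(1-T)^2}=1+2T.$$
Setting $T=1$ gives $\chi(P_3,R/\fe)=3$.
\end{proof}

\begin{theorem}\label{thm-pos}
There is an admissible pair $(M,N)$ over $R$ such that
$$\dim M=\dim N=2\quad\text{and}\quad\chi(M,N)=12n(9-n).$$
If $n\geqslant9$, then $(M\oplus P^{\oplus(n-9)},N)$ is an admissible pair of two-dimensional modules with intersection multiplicity zero.
\end{theorem}

\begin{proof}
Lemma \ref{lem-classes} gives
\begin{align}
3n[E_3]&=3[P_3]-n[P]&&\text{in }G_0(Y),\tag{5.7}\\
3n([E_1]+[E_2])&=3[P_1]+3[P_2]-3n[P']+n[P]&&\text{in }G_0(R).\tag{5.8}
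\end{align}
By the same lemma, each of $P_1,P_2,P_3,P,P'$ has a finite free resolution whose ranks have alternating sum zero. So the left sides of (5.7) and (5.8) vanish in $G_0(R)$.

By Lemma \ref{lem-isolated}, we may apply Corollary \ref{cor-approx} to $E_3^{\oplus3n}$ and to $(E_1\oplus E_2)^{\oplus3n}$. Call the resulting modules $M$ and $N$. They have finite projective dimension and dimension two, with $\Supp M\subseteq Y$ and $\Supp N=Z$. So $(M,N)$ is admissible by Lemma \ref{lem-numbers}. By Lemma \ref{lem-planes},
$$[M]=3n[E_3]\ \text{ in }G_0(Y),\qquad[N]=3n([E_1]+[E_2])\ \text{ in }G_0(Z).$$

Since $P_3$ and $P$ have finite projective dimension and support in $Y$, the functions $\chi(P_3,-)$ and $\chi(P,-)$ are defined on $G_0(Z)$. The class $[N]$ is a sum of $12n$ classes of the form $[R/\fe]$, so Lemma \ref{lem-numbers} yields
$$\chi(P_3,N)=36n\quad\text{and}\quad\chi(P,N)=12n.$$
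Since $N$ has finite projective dimension, $\chi(-,N)$ is defined on $G_0(Y)$. Applying it to (5.7), we get
$$\chi(M,N)=3\cdot36n-n\cdot12n=12n(9-n).$$
The last assertion follows from this and $\chi(P,N)=12n$.
\end{proof}

\begin{corollary}\label{cor-pos}
Over every field with more than five elements, there is a four-dimensional isolated hypersurface singularity having admissible pairs $(M,N)$ and $(M',N)$ of two-dimensional modules with $\chi(M,N)<0$ and $\chi(M',N)=0$.
\end{corollary}

\begin{proof}
The polynomial $X(X^4-1)$ has at most five roots, so a suitable $\mu$ exists. At least one of $7$ and $8$ is non-zero in the field, so Theorem \ref{thm-pos} applies with $n=10$ or $n=11$.
\end{proof}

\begin{observation}
\begin{enumerate}
\item[]
\item Every admissible pair over $R$ satisfies (D) by \cite{Ho}, and (V) by \cite{R1,GS}. Thus (P) is not a consequence of the other two statements over a given ring.
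\item Among Cohen--Macaulay rings, four is the least dimension in which (P) can fail for an admissible pair. In smaller dimension, one of two modules of complementary dimensions has grade at most one, and positivity is known in that case (\cite{F}).
\end{enumerate}
\end{observation}

\section{\bf Vanishing}

In this section we disprove (V) for admissible pairs. We start from a pair over a complete intersection, where the multiplicity has to be zero, and then pass to a finite extension built from a syzygy module. Finite extensions were used in a similar way by Miller and Singh \cite{MS} to separate length from Dutta multiplicity.

Let $k$ be any field, and let $A$ be the localization of $k[x,y,u,v]/(xy-uv)$ at the origin. By \cite{DHM}, there is an $A$-module $D$ of finite length and projective dimension three such that
$$\chi(D,A/(x,u))=-1.\eqno{(6.1)}$$
Let $F$ be its minimal free resolution.

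Fix $r\geqslant2$, and let $C$ be the localization at the origin of
$$k[x_i,y_i,u_i,v_i\mid1\leqslant i\leqslant r]/(x_iy_i-u_iv_i\mid1\leqslant i\leqslant r).$$
It is a complete intersection of dimension $3r$. Let $F^{(i)}$ be the base change of $F$ along the $i$-th natural map $A\to C$, and put
$$G:=F^{(1)}\otimes_C\cdots\otimes_CF^{(r)},\qquad B:=C/(x_1-x_2),\qquad W:=C/(x_1,u_1,\dots,x_r,u_r).$$
As $\dim C/(x_1,x_2)=3r-2$, the sequence $x_1-x_2,x_2$ is $C$-regular. So $B$ is a complete intersection of dimension $3r-1$, and $W$ is a regular quotient ring of $B$ of dimension $2r$.

The perfect complex $G$ is exact on the punctured spectrum of $C$. It therefore defines a homomorphism
$$\chi_G:G_0(C)\to\mathbb Z,\qquad\chi_G(L):=\sum_i(-1)^i\ell(H_i(G\otimes_CL)).$$

\begin{lemma}\label{lem-chiG}
We have $\chi_G(B)=0$ and $\chi_G(W)=(-1)^r$.
\end{lemma}

\begin{proof}
The first equality holds because $[B]=0$ in $G_0(C)$. The complex $G\otimes_CW$ is the localization at the origin of the $r$-th tensor power over $k$ of $F\otimes_AA/(x,u)$. The homology of that tensor power is supported at the origin. So the second equality follows from the K\"unneth formula and (6.1).
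\end{proof}

\begin{lemma}\label{lem-extension}
Let $R$ be a local ring with residue field $k$ which contains $B$ and is a finitely generated maximal Cohen--Macaulay $B$-module. Then $R$ is Cohen--Macaulay of dimension $3r-1$, and there is an admissible pair $(M,N)$ over $R$ with
$$\dim M=3r-4,\qquad\dim N=2,\qquad\chi(M,N)=\chi_G(R).$$
\end{lemma}

\begin{proof}
The first assertion is clear. Put
$$F':=F^{(1)}\otimes_CR,\qquad F'':=F^{(2)}\otimes_C\cdots\otimes_CF^{(r)}\otimes_CR,$$
and let $M:=H_0(F')$ and $N:=H_0(F'')$. Let $\fa$ be the ideal of $B$ generated by the variables with index $1$, and let $\fb$ be the ideal generated by the variables with index at least $2$.

Since $F$ is split exact on the punctured spectrum of $A$, the homology of $F'$ is supported in $V(\fa R)$ and that of $F''$ is supported in $V(\fb R)$. As $D$ maps onto $k$, we have $\Supp M=V(\fa R)$ and $\Supp N=V(\fb R)$. These sets meet only in the closed point. Because $R$ is a finite extension of $B$,
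$$\dim M=\dim B/\fa=3(r-1)-1,\qquad\dim N=\dim B/\fb=\dim A/(x)=2.$$
Hence $\grade R/\fa R=3$ and $\grade R/\fb R=3(r-1)$. These numbers are the lengths of $F'$ and $F''$. By Lemma \ref{lem-acyclic}, the two complexes are free resolutions of $M$ and $N$. So $(M,N)$ is admissible and $\Tor^R_i(M,N)\cong H_i(G\otimes_CR)$. Lengths over $R$ and over $C$ agree, which gives the last equality.
\end{proof}

\begin{theorem}\label{thm-van}
Let $k$ be any field.
\begin{enumerate}
\item There exist a five-dimensional Cohen--Macaulay local domain, essentially of finite type over $k$, and an admissible pair $(M,N)$ over it with $\dim M=\dim N=2$ and $\chi(M,N)=-1$.
\item There exist an eight-dimensional Gorenstein local ring, essentially of finite type over $k$, and an admissible pair $(M,N)$ over it with $\dim M=5$, $\dim N=2$ and $\chi(M,N)=-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take $r=2$. The element $x_1=x_2$ is $B$-regular, and $B[x_1^{-1}]$ is a localization of $k[x_1,u_1,v_1,u_2,v_2]$. So $B$ is a domain, and $y_1=u_1v_1/x_1$ is not a square in its field of fractions. Consequently $B':=B[z]/(z^2-y_1)$ is a local domain with residue field $k$.

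Let $L:=\Ker(B\to W)$. Since $\depth B=5$ and $\depth W=4$, the $B$-module $L$ is maximal Cohen--Macaulay. Put
$$R:=B\oplus Lz\subseteq B'.$$
This is a subring over which $B'$ is integral, so it is a local domain with residue field $k$. By Lemma \ref{lem-chiG},
$$\chi_G(R)=2\chi_G(B)-\chi_G(W)=-1.$$
Now apply Lemma \ref{lem-extension}.

(2) Take $r=3$, so that $\dim B=8$ and $\dim W=6$. Choose an exact sequence
$$0\to L\to B^{\oplus c}\to B\to W\to0.\eqno{(6.2)}$$
Then $L$ is maximal Cohen--Macaulay. Since $B$ and $W$ are Gorenstein, $\Ext^i_B(W,B)$ vanishes for $i\neq2$ and is isomorphic to $W$ for $i=2$. Dualizing (6.2) thus gives an exact sequence
$$0\to B\to B^{\oplus c}\to\Hom_B(L,B)\to W\to0.\eqno{(6.3)}$$
From (6.2), (6.3) and Lemma \ref{lem-chiG} we obtain
$$\chi_G(L)=\chi_G(\Hom_B(L,B))=\chi_G(W)=-1.$$

The trivial extension $R_0:=B\ltimes L$ is a Cohen--Macaulay local ring with canonical module $\omega:=\Hom_B(R_0,B)$, and $R:=R_0\ltimes\omega$ is Gorenstein (\cite[Theorems 3.3.6 and 3.3.7]{BH}). As a $B$-module, $R\cong B^{\oplus2}\oplus L\oplus\Hom_B(L,B)$ is maximal Cohen--Macaulay, and $\chi_G(R)=-2$. The assertion again follows from Lemma \ref{lem-extension}.
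\end{proof}

\begin{observation}
Completion preserves dimensions, projective dimensions and lengths, so Theorems \ref{thm-dim}, \ref{thm-pos} and \ref{thm-van} also give counterexamples over complete local rings. Over complete intersections, admissible pairs satisfy (V), and by Corollary \ref{cor-pos} they need not satisfy (P). Our results do not decide whether they satisfy (D) over complete intersections of codimension at least two.
\end{observation}

\end{document}
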